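\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\def\A{\mathbb A}\def\C{\mathbb C}\def\F{\mathbb F}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\cO{\mathcal O}\def\cV{\mathcal V}\def\cL{\mathcal L}
\def\fa{\mathfrak a}\def\fl{\mathfrak l}\def\fm{\mathfrak m}\def\fn{\mathfrak n}\def\fq{\mathfrak q}\def\fM{\mathfrak M}
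\def\rN{\mathrm N}
\def\rb{\overline\rho}\def\Wb{\overline W}\def\kb{\overline k}

\title{On integral period relations for base change of modular forms to real abelian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $f$ be a newform of weight two and squarefree level, and let $E$ be a real abelian field. Under Taylor--Wiles hypotheses, we prove that the canonical period of the base change of $f$ to $E$ is the $[E:\Q]$-th power of the canonical period of $f$, up to a $p$-adic unit. This gives the $p$-part of the Bloch--Kato formula for the adjoint motive of $f$ over $E$. The quadratic case is due to Tilouine and Urban \cite{TU}. The prime $p$ may be non-ordinary, and no Euler system is used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f=\sum a_ne^{2\pi inz}$ be a normalized newform of weight two on $\Gamma_0(N)$, with $N$ squarefree. Let $p\geq7$ be a prime not dividing $N$. Fix an isomorphism $\C\simeq\overline\Q_p$, and let $v$ be the resulting valuation on $\C$, with $v(p)=1$. We call $x$ \emph{integral} if $v(x)\geq0$ and a \emph{unit} if $v(x)=0$. We write $x\sim y$ if $x/y$ is a unit. Let $\cO$ be the ring of integers of a sufficiently large finite extension $\mathcal K$ of $\Q_p$, with uniformizer $\varpi$ and residue field $k$. Let $\rho:G_\Q\to\GL_2(\cO)$ be the Galois representation of $f$ and $\rb$ its reduction. We assume throughout:
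\begin{itemize}
\item[(H)] The image of $\rb$ contains a conjugate of $\SL_2(\F_p)$, and $\rb$ is ramified at every prime dividing $N$.
\end{itemize}
For a given $f$, this excludes only finitely many $p$.

We say that a number field $E$ is \emph{admissible} if it is totally real, abelian over $\Q$, and unramified at the primes dividing $pN$. For such a field of degree $d$, let $f_E$ be the base change of $f$. It is a Hilbert newform of parallel weight two and level $\fn=N\cO_E$. Let $\eta_E\in\cO$ be its congruence number (see \S\,\ref{SS:Hecke}). The \emph{canonical period} of $f_E$ is
\[
\Omega_E=\frac{L(1,f_E,\Ad)}{\pi^d\,\eta_E},\qquad\text{where}\quad L(s,f_E,\Ad)=\prod_{\chi}L(s,f,\Ad\otimes\chi).
\]
Here $\chi$ runs over the characters of $\Gal(E/\Q)$, and $L$-functions have no archimedean factors. Up to a unit, $\Omega_E$ is $\pi^{2d}$ times the Petersson norm of $f_E$, divided by $\eta_E$. For $E=\Q$ it is the product of the two periods $\Omega^\pm$ of $f$ defined by modular symbols. The Bloch--Kato conjecture predicts the following integral period relation.

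\begin{conj}\label{C:main}
For every admissible field $E$ of degree $d$, we have $\Omega_E\sim\Omega_\Q^{\,d}$.
\end{conj}

\begin{rmk}
The question goes back to the conjectures of Doi, Hida and Ishii \cite{DHI} and of Hida \cite[Conjecture 5.1]{Hid99} on twisted adjoint $L$-values. Tilouine and Urban \cite[\S\,4]{TU} formulated a general period relation for totally real base change, in terms of cohomological periods. They proved the quadratic case, also in higher weight. Lv and Xie \cite{LX} compared canonical periods for quadratic extensions of totally real fields at ordinary primes, using main conjectures. Ricoul \cite{Ric} proved one divisibility for real quadratic base change of $\GL_3$. We know of no earlier result of this kind for a cyclic field of odd degree.
\end{rmk}

Our main result settles the conjecture.

\begin{thm}\label{T:main}
Conjecture \ref{C:main} is true.
\end{thm}

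Let $\Ad^0\rho$ be the trace zero adjoint representation. Put $W=\Ad^0\rho\otimes\mathcal K/\cO$, and let $\Sel(E)=H^1_f(E,W)$ be the Bloch--Kato Selmer group.

\begin{corollary}\label{C:BK}
Let $E$ be admissible. Then $\Sel(E)$ is finite, and a generator of its Fitting ideal over $\cO$ is equal, up to a unit, to
\[
\prod_\chi\frac{L(1,f,\Ad\otimes\chi)}{\pi\,\Omega^+\Omega^-},
\]
where $\chi$ runs over the characters of $\Gal(E/\Q)$.
\end{corollary}

\begin{corollary}\label{C:DHI}
Let $E$ be admissible of degree prime to $p$. The following are equivalent.
\begin{itemize}
\item[(1)] The product of $L(1,f,\Ad\otimes\chi)/\pi\Omega^+\Omega^-$ over the non-trivial characters $\chi$ of $\Gal(E/\Q)$ is not a unit.
\item[(2)] The form $f_E$ is congruent to a Hilbert newform of parallel weight two, level $\fn$ and trivial central character which is not a base change from $\Q$.
\end{itemize}
\end{corollary}

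\begin{rmk}
Corollary \ref{C:BK} is the $p$-part of the Bloch--Kato formula for the adjoint of $f$ over $E$. See \cite{DFG} for $E=\Q$ and \cite{TU} for quadratic $E$. For ordinary $p$ and suitable $\chi$, Loeffler and Zerbes \cite{LZ} bounded twisted symmetric square Selmer groups from above by an Euler system. Corollary \ref{C:DHI} is the description of congruence primes predicted in \cite{DHI}. Our formula concerns the product over $\chi$; we do not separate its factors. We also do not treat higher weight or non-minimal level.
\end{rmk}

Put
\[
\delta(E)=v(\Omega_E)-[E:\Q]\,v(\Omega_\Q).
\]
The inequality $\delta(E)\leq0$ follows the pattern of \cite{TU}: we factor an $L$-value that is integral with respect to $\Omega_E$. This needs the simultaneous non-vanishing modulo $p$ of $d$ twisted $L$-functions of $f$, which we prove.

The inequality $\delta(E)\geq0$ is an upper bound for $\Sel(E)$, and here the argument is different. We first show that $\delta(E)/[E:\Q]$ can only decrease in suitable $p$-extensions. A negative value of $\delta(E)$ would therefore force $\delta$ to drop by an amount of order $p^m$ in the top layer of a cyclic extension of degree $p^m$. Twisted adjoint $L$-values are integral, so such a drop must come from growth of the Selmer group. The next theorem provides extensions in which that growth cannot occur.

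\begin{thm}\label{T:Selmer}
Let $E$ be admissible. There is a constant $C$ such that, for every large $m$, there is a cyclic extension $F/\Q$ of degree $p^m$ with the following properties.
\begin{itemize}
\item[(1)] If $q$ ramifies in $F$, then $q\nmid pN$, $q\equiv1\pmod p$, $q$ splits completely in $E$, and $\rb(\Frob_q)$ has eigenvalues $2$ and $1/2$.
\item[(2)] Some prime is totally ramified in $F$, and $2$ is inert in $F$.
\item[(3)] $\dim_k\Sel(EF)[\varpi]\leq C$.
\end{itemize}
\end{thm}

The proof of Theorem \ref{T:Selmer} builds on the method of Mazur and Rubin \cite{MR04,MR18} for lowering Selmer ranks by twisting. Congruences between twists by tame characters of $p$-power order were used for non-vanishing problems by Kriz and Nordentoft \cite{KN}.

In \S\,\ref{S:notation} we recall the known results that we need. In \S\,\ref{S:proof} we deduce Theorem \ref{T:main} and its corollaries from the results of the last three sections, which are independent of one another. These contain the integrality theorems (\S\,\ref{S:integrality}), the proof of Theorem \ref{T:Selmer} (\S\,\ref{S:Selmer}), and the non-vanishing modulo $p$ (\S\,\ref{S:nonvanishing}).

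\section{Notation and known results}\label{S:notation}

In this section $E$ is admissible of degree $d$ and discriminant $D_E$. The group $\SL_2(\F_p)$ is perfect, so the image of $\rb$ still contains it after restriction to any solvable extension of $\Q$. A congruence between integral numbers is meant modulo the maximal ideal of $\overline\Z_p$.

\subsection{Hilbert modular forms}\label{SS:Hilbert}
Our Hilbert modular forms are holomorphic, of parallel weight, and not necessarily cuspidal. Their Fourier coefficients $c(\fa,h)$ are normalized as in \cite{Shi78}. We call $h$ \emph{integral} if its level is prime to $p$ and all its Fourier coefficients, including the constant terms, are integral. By the $q$-expansion principle \cite{Rap,DR}, these are exactly the forms that extend to the smooth integral model over $\overline\Z_p$. We use two consequences.
\begin{itemize}
\item[(Q1)] Integrality is preserved by the action of $\GL_2(\A_{E,f}^{(p)})$. In particular, it is preserved by traces between levels prime to $p$, by Atkin--Lehner operators, and by Hecke operators prime to $p$.
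\item[(Q2)] A form of weight one and level prime to $p$ is integral as soon as its non-constant coefficients are.
\end{itemize}
If (Q2) failed, some form of weight one in characteristic $p$ would have a non-zero constant expansion on a component. Its $(p-1)$-th power would be a multiple of the Hasse invariant, whose divisor is non-empty and reduced \cite{Gor}. This is impossible.

For forms $h,h'$ of weight two, level $K_0(\fM)$ and trivial central character, one of them cuspidal, we put
\[
(h,h')_\fM=\int h\,\overline{h'}\,\prod dx\,dy .
\]
The integral is over $\GL_2(E)^+\backslash(\mathfrak H^d\times\GL_2(\A_{E,f}))/\A_{E,f}^\times K_0(\fM)$, and we do not divide by the volume. Since $\fn$ is squarefree, the Petersson norm formula \cite[\S\,2]{CST} gives $(f_E,f_E)_\fn\sim\pi^{-3d}L(1,f_E,\Ad)$. Hence
\begin{equation}\label{E:Petersson}
\Omega_E\sim\pi^{2d}(f_E,f_E)_\fn/\eta_E .
\end{equation}

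\subsection{Hecke algebras}\label{SS:Hecke}
Consider the $\cO$-algebra generated by the $T_\fq$, $\fq\nmid pN$, acting on cusp forms of weight two, level $\fn$ and trivial central character. Let $\T_E$ be its localization at the maximal ideal $\fm$ defined by $f_E$, and let $\lambda:\T_E\to\cO$ be the eigensystem of $f_E$. Then $\eta_E$ is a generator of $\lambda(\mathrm{Ann}(\ker\lambda))$. By (H), every eigenform that occurs in $\T_E$ is new of level $\fn$.

Let $B$ be a totally definite quaternion algebra over $E$ of discriminant $\fn^-\mid\fn$. Let $R$ be an Eichler order of level $\fn/\fn^-$, and put $X_B=B^\times\backslash\widehat B^\times/\widehat E^\times\widehat R^\times$.

\begin{thm}[Wiles, Taylor--Wiles, Diamond, Fujiwara]\label{T:RT}
\noindent
\begin{itemize}
\item[(1)] $\T_E$ is a complete intersection. It is the universal ring for deformations of $\rb|_{G_E}$ that have cyclotomic determinant, are finite flat above $p$, have unipotent inertia above $N$, and are unramified elsewhere.
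\item[(2)] The localization at $\fm$ of the module of $\cO$-valued functions on $X_B$ is free of rank one over $\T_E$.
\end{itemize}
\end{thm}

This is the minimal case of the Taylor--Wiles method \cite{Wil,TW,Dia,Fuj}; see also \cite[\S\S\,2--3]{Tay} for patching on $X_B$. It applies because of (H) and because $p$ is unramified in $E$. Indeed, Taylor--Wiles primes exist and all the local deformation rings are formally smooth, so the patched module is free over a power series ring.

By (1), $\Sel(E)$ is dual to $\ker\lambda/(\ker\lambda)^2$, and $\Sel(E)[\varpi]$ is the tangent space of $\T_E/\varpi$. By the numerical criterion \cite[Theorem 5.3]{DDT},
\begin{equation}\label{E:eta}
\#\Sel(E)=\#(\cO/\eta_E).
\end{equation}
Let $\phi_B:X_B\to\cO$ be the eigenfunction attached to $f_E$, normalized to be non-zero modulo $\varpi$. Put $\langle\phi_B,\phi_B\rangle=\sum_x\phi_B(x)^2/w_x$, where the $w_x$ are the orders of the stabilizers. The $w_x$ are prime to $p$, so the pairing is perfect, and (2) gives $\langle\phi_B,\phi_B\rangle\sim\eta_E$.

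\subsection{Anticyclotomic twists}
For an Artin representation $\tau$ of $G_E$, we normalize $L(s,f_E\otimes\tau)$ to have centre $s=1$.

\begin{thm}[Hung]\label{T:Hung}
Let $K/E$ be a totally imaginary quadratic extension, unramified above $pN$. Assume that the number of primes dividing $\fn$ and inert in $K$ is congruent to $d$ modulo $2$. Let $\fl$ be a prime of $E$ of degree one whose residue characteristic does not divide $pND_K$. Then there is a finite order Hecke character $\psi$ of $K$, of $\fl$-power conductor and trivial on $\A_E^\times$, such that
\[
L(1,f_E\otimes\Ind_K^E\psi)\sim\Omega_E .
\]
\end{thm}

To see this, let $\fn^-$ be the product of the inert primes dividing $\fn$. Let $P(\psi)$ be the sum of $\phi_B$ against $\psi$ over the Gross points of the conductor of $\psi$. The explicit Waldspurger formula \cite[\S\,1]{CST} gives
\[
L(1,f_E\otimes\Ind\psi)=u\cdot\pi^{2d}(f_E,f_E)_\fn\,\frac{P(\psi)P(\psi^{-1})}{\langle\phi_B,\phi_B\rangle}
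\]
with a unit $u$. The non-vanishing theorem of Hung \cite{Hun}, which extends \cite{Vat,CH} using \cite{CV}, says that $P(\psi)$ is a unit for all but finitely many characters $\psi$ of the $\fl$-anticyclotomic $\Z_\ell$-extension of $K$. Now use \eqref{E:Petersson} and $\langle\phi_B,\phi_B\rangle\sim\eta_E$.

\subsection{Modular symbols}\label{SS:symbols}
For $x\in\mathbb P^1(\Q)$ put
\[
[x]=2\pi i\int_{i\infty}^xf(z)\,dz,\qquad\varphi^\pm(x)=\frac{[x]\pm[-x]}{\Omega^\pm}.
\]
We choose $\Omega^\pm$ so that $\varphi^\pm$ takes values in $\cO$ and has non-zero reduction $\overline\varphi^\pm$. Since $\rb$ is irreducible, these are the usual cohomological periods. Hida's formula \cite{Hid81}, together with the freeness of $H^1(X_0(N),\cO)^\pm_\fm$ over $\T_\Q$, gives
\begin{equation}\label{E:Hida}
\Omega_\Q\sim\Omega^+\Omega^-
\end{equation}
(see \cite[\S\,4.4]{DDT}).

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

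Let $E$ be admissible of degree $d$.

\subsection{The inequality $\delta(E)\leq0$}
Write each character of $\Gal(E/\Q)$ as $\chi=\chi'\chi_3$, where $\chi'$ has conductor prime to $3$ and $\chi_3$ has $3$-power conductor. Apply Theorem \ref{T:nonvanishing} to the finitely many $\chi'$. We get a large $n$ such that
\[
L(1,f\otimes\chi\varepsilon_\pm)\sim\Omega^\pm\quad\text{for all }\chi,
\]
where $\varepsilon_+$ and $\varepsilon_-$ are an even and an odd primitive character modulo $3^n$. Let $\tau=(\varepsilon_+\oplus\varepsilon_-)|_{G_E}$. By \eqref{E:Hida},
\[
L(1,f_E\otimes\tau)=\prod_\chi L(1,f\otimes\chi\varepsilon_+)L(1,f\otimes\chi\varepsilon_-)\sim\Omega_\Q^{\,d}.
\]
By Theorem \ref{T:RS}(1), $L(1,f_E\otimes\tau)/\Omega_E$ is integral. Hence $\delta(E)\leq0$.

\subsection{Extensions of degree $p$}

\begin{prop}\label{P:monotone}
Let $E_1\subset E_2$ be admissible fields with $[E_2:E_1]=p$. Let $\Sigma$ be the set of primes of $E_1$ that ramify in $E_2$. Suppose that, for each $\fq\in\Sigma$, we have $\rN\fq\equiv1\pmod p$ and $\rb(\Frob_\fq)$ has eigenvalues $2$ and $1/2$. Then $\delta(E_2)\leq p\,\delta(E_1)$.
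\end{prop}

\begin{proof}
Since $N>1$, we can choose $K/E_1$ as in Theorem \ref{T:Hung} such that all primes of $\Sigma$ are inert in $K$. Choose $\fl\notin\Sigma$, let $\psi$ be given by that theorem, and put $\tau=\Ind\psi$. For $\fq\in\Sigma$ we have $\psi(\fq\cO_K)=1$. So the inverse Euler factor of $L(s,f_{E_1}\otimes\tau)$ at $\fq$, evaluated at $s=1$, is
\[
\det\bigl(1-\rho(\Frob_\fq)^2\,\rN\fq^{-2}\bigr)\equiv(1-4)(1-\tfrac14),
\]
which is a unit. Hence $L^\Sigma(1,f_{E_1}\otimes\tau)\sim\Omega_{E_1}$, where $L^\Sigma$ omits the Euler factors in $\Sigma$. By Theorem \ref{T:RS}(2), the same holds for $\tau\otimes\xi$, for every character $\xi$ of $\Gal(E_2/E_1)$. Omitting the primes above $\Sigma$ over $E_2$, we get
\[
L^\Sigma(1,f_{E_2}\otimes\tau|_{G_{E_2}})=\prod_\xi L^\Sigma(1,f_{E_1}\otimes\tau\otimes\xi)\sim\Omega_{E_1}^{\,p}.
\]
By Theorem \ref{T:RS}(1) over $E_2$, the left side divided by $\Omega_{E_2}$ is integral.
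\end{proof}

\subsection{The inequality $\delta(E)\geq0$}
Let $C$ and $F$ be as in Theorem \ref{T:Selmer}, with $m$ large. Let $F_j\subset F$ be the subfield of degree $p^j$. The field $E_j=EF_j$ is admissible of degree $dp^j$.

Suppose that a prime $\fq$ of $E_j$ above $q$ ramifies in $E_{j+1}$. Then $q$ ramifies in $F$, and the residue degree of $\fq$ is a power of $p$. So $\rb(\Frob_\fq)$ again has eigenvalues $2$ and $1/2$, and Proposition \ref{P:monotone} applies to every layer. We obtain
\begin{equation}\label{E:upper}
\delta(E_m)-\delta(E_{m-1})\leq(p-1)\,\delta(E_{m-1})\leq(p-1)p^{m-1}\,\delta(E).
\end{equation}
On the other hand, by the definition of the canonical period,
\begin{equation}\label{E:difference}
\delta(E_m)-\delta(E_{m-1})=\sum_{\chi,\xi}v\left(\frac{L(1,f,\Ad\otimes\chi\xi)}{\pi\Omega_\Q}\right)-\bigl(v(\eta_{E_m})-v(\eta_{E_{m-1}})\bigr).
\end{equation}
Here $\chi$ runs over the characters of $\Gal(E/\Q)$, and $\xi$ over the faithful characters of $\Gal(F/\Q)$.

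We first bound the sum. Each $\chi\xi$ is even, has conductor prime to $pN$, and satisfies $(\chi\xi)^2\neq1$. By Theorem \ref{T:adjoint}, its term is at least $-v(1-u_\chi\xi(2)^2)$, where $u_\chi=\chi(2)^2/4$. As $2$ is inert in $F$, the values $\xi(2)^2$ run over the primitive $p^m$-th roots of unity. Thus
\[
\prod_\xi\bigl(1-u_\chi\xi(2)^2\bigr)=\sum_{i=0}^{p-1}u_\chi^{ip^{m-1}}.
\]
This is a unit if $u_\chi\not\equiv1$. If $u_\chi\equiv1$, it has valuation $1$ for large $m$. So the sum in \eqref{E:difference} is at least $-d$.

\begin{lemma}\label{L:growth}
For large $m$ we have $v(\eta_{E_m})-v(\eta_{E_{m-1}})\leq C$.
\end{lemma}

\begin{proof}
Let $\sigma$ generate $\Gal(E_m/E)$. Put $\gamma=\sigma^{p^{m-1}}$ and $\nu=1+\gamma+\cdots+\gamma^{p-1}$. On $\Sel(E_m)$, the operator $\nu$ is corestriction to $E_{m-1}$ followed by restriction. So its image has order at most $\#\Sel(E_{m-1})$. Its kernel is dual to $Z/\nu Z$, where $Z$ is the Pontryagin dual of $\Sel(E_m)$.

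The $\cO$-module $Z$ has at most $C$ generators. Hence $(\sigma^{p^j}-1)Z\subset\varpi Z$ once $p^j\geq C$. If an automorphism $g$ satisfies $(g-1)Z\subset\varpi^iZ$ with $i\geq1$, then $(g^p-1)Z\subset\varpi^{i+1}Z$. Therefore $(\gamma-1)Z\subset p\varpi Z$ when $m$ is large in terms of $C$ and $\cO$. Then $\nu Z=pZ$ by Nakayama's lemma, and $\#(Z/\nu Z)\leq\#(\cO/p)^C$. Now apply \eqref{E:eta} to $E_m$ and $E_{m-1}$.
\end{proof}

Combining \eqref{E:upper}, \eqref{E:difference} and Lemma \ref{L:growth}, we find
\[
(p-1)p^{m-1}\,\delta(E)\geq-d-C
\]
for all large $m$. Hence $\delta(E)\geq0$, and Theorem \ref{T:main} is proved.

\subsection{Proof of the corollaries}
By Theorem \ref{T:main} and \eqref{E:Hida}, the product in Corollary \ref{C:BK} is $\eta_E$ up to a unit. So that corollary follows from \eqref{E:eta}.

In Corollary \ref{C:DHI}, the product is $\eta_E/\eta_\Q$ up to a unit. Restriction of deformations gives a map $\T_E\to\T_\Q$. It is surjective, because restriction is injective on tangent spaces. By \eqref{E:eta} and the numerical criterion, it is an isomorphism exactly when $\eta_E\sim\eta_\Q$. Both rings are reduced and flat over $\cO$. So (1) says that some eigenform of $\T_E$ does not come from $\T_\Q$.

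It remains to show that an eigenform of $\T_E$ which is a base change comes from $\T_\Q$. Its Galois representation extends to a representation $\rho'$ of $G_\Q$. After twisting by a character of $\Gal(E/\Q)$, we may assume that $\rho'$ lifts $\rb$. As $p\nmid d$, the determinant of $\rho'$ is then cyclotomic, and $\rho'$ is unramified at the primes that ramify in $E$. The conditions at $p$ and $N$ descend, since $E$ is unramified there. Theorem \ref{T:RT}(1) for $\Q$ now gives the claim.

\section{Integrality of Rankin--Selberg and twisted adjoint $L$-values}\label{S:integrality}

Let $E$ be admissible of degree $d$. The arguments here are the classical ones of Shimura, Sturm and Hida, with the powers of $p$ kept track of.

\begin{lemma}\label{L:projection}
Let $h$ be an integral form of weight two, trivial central character and level $\fM$, with $\fn\mid\fM$. Then $\pi^{2d}(h,f_E)_\fM/\Omega_E$ is integral.
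\end{lemma}

\begin{proof}
Let $h'$ be the trace of $h$ to level $\fn$. It is integral by (Q1), and $(h,f_E)_\fM=(h',f_E)_\fn$. The ideal $\fm$ is not Eisenstein, so the $\fm$-component $h''$ of $h'$ is an integral cusp form. Choose $t\in\mathrm{Ann}(\ker\lambda)$ with $\lambda(t)=\eta_E$. Then
\[
t\,h''=\eta_E\,\frac{(h',f_E)_\fn}{(f_E,f_E)_\fn}\,f_E
\]
is integral. Take the first Fourier coefficient and use \eqref{E:Petersson}.
\end{proof}

\subsection{Rankin--Selberg values}
Let $\tau$ be a totally odd two-dimensional Artin representation of $G_E$, unramified above $p$. Assume that $\tau$ is a sum of two characters, or is induced from a totally imaginary quadratic extension. For a finite set $\Sigma$ of primes of $E$ not above $p$, put
\[
\cL^\Sigma(\tau)=L^\Sigma(1,f_E\otimes\tau)/\Omega_E .
\]

\begin{thm}\label{T:RS}
\noindent
\begin{itemize}
\item[(1)] $\cL^\Sigma(\tau)$ is integral.
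\item[(2)] Let $\xi$ be a character of $G_E$ of $p$-power order, unramified outside $\Sigma$. Then $\cL^\Sigma(\tau\otimes\xi)$ is a unit if and only if $\cL^\Sigma(\tau)$ is.
\end{itemize}
\end{thm}

\begin{proof}
There is a form $g$ of weight one and character $\omega=\det\tau$ whose Dirichlet series is $L^\Sigma(s,\tau)$. It is the $\Sigma$-depletion of a theta series or of an Eisenstein series. Let $g_\xi$ be the form attached in the same way to $\tau\otimes\xi$, so that $c(\fa,g_\xi)=\xi(\fa)c(\fa,g)$.

Choose an ideal $\fM$ divisible by $\fn$ and by the levels of $g$ and $g_\xi$. We take its prime factors to be the primes of $\Sigma$ together with the primes dividing $\fn$ or the conductor of $\tau$. At each prime $\fq\mid\fM$ outside $\Sigma$, one of $f_E$ and $g$ has an Euler factor of degree at most one. Comparing Euler factors, we get
\[
L^\Sigma(s,f_E\otimes\tau)=L^\fM(2s-1,\omega)\sum_\fa c(\fa,f_E)\,c(\fa,g)\,\rN\fa^{-s},
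\]
where $L^\fM$ omits the primes dividing $\fM$.

Let $G_\omega$ be the holomorphic Eisenstein series of weight one, level $\fM$ and character $\omega^{-1}$ that occurs in the Rankin--Selberg integral for this series \cite[\S\,4]{Shi78}. In the language of \cite[\S\,19]{Jac}, it is the central value of the Eisenstein series attached to the following Schwartz function $\Phi$.
\begin{itemize}
\item At a real place, $\Phi_w$ is the Gaussian of weight one.
\item At a finite place $w\nmid\fM$, it is the characteristic function of $\cO_w^2$.
\item At $w\mid\fM$, it is $\Phi_w(x,y)=\mathbf 1_{\fM\cO_w}(x)\,\mathbf 1_{\cO_w^\times}(y)\,\omega_w(y)^{\pm1}$, with the sign that makes $gG_\omega$ invariant under $K_0(\fM)$.
\end{itemize}
We give $\cO_w^\times$ volume one. For $E=\Q$ and $\fM=(M)$, this is, up to a unit, the value at $s=0$ of $\pi^{-1}\sum_{c,n}\omega(n)(cMz+n)^{-1}|cMz+n|^{-2s}$.

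At $w\mid\fM$, the section defined by $\Phi_w$ is supported on the product of the Borel subgroup and $K_0(\fM)_w$. So the integral of level $\fM$ unfolds with no index factor. Each real place contributes $\pi^{-2}$, up to powers of $2$ and $i$. The result is
\begin{equation}\label{E:unfold}
L^\Sigma(1,f_E\otimes\tau)=u\cdot\pi^{2d}\,(gG_\omega,f_E)_\fM .
\end{equation}
Here $u$ is a product of a root of unity and half-integral powers of $2$, $D_E$ and $\rN\fM$, so it is a unit.

The non-constant coefficients of $G_\omega$ are products of local factors
\[
\int_{E_w^\times}\widehat\Phi_w(at,t^{-1})\,\omega_w(t)^{\pm1}\,d^\times t,
\]
where $\widehat\Phi_w$ is the partial Fourier transform. The integrand is $\cO_w^\times$-invariant and compactly supported. Hence each factor is a finite linear combination of values of $\omega_w$. The coefficients of this combination do not depend on $\omega$, and they lie in the ring generated by $(D_E\rN\fM)^{-1/2}$ and roots of unity. By (Q2), $g$ and $G_\omega$ are integral. Now (1) follows from \eqref{E:unfold} and Lemma \ref{L:projection}.

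The values of $\xi$ are congruent to $1$. So the non-constant coefficients of $g_\xi-g$ and of $G_{\omega\xi^2}-G_\omega$ lie in a proper principal ideal $(\beta)$ of $\overline\Z_p$. By (Q2), the constant terms do as well. Lemma \ref{L:projection}, applied to $(g_\xi G_{\omega\xi^2}-gG_\omega)/\beta$, gives (2).
\end{proof}

\subsection{Twisted adjoint values}

\begin{thm}\label{T:adjoint}
Let $\chi$ be an even primitive Dirichlet character of conductor $c$ prime to $pN$, with $\chi^2\neq1$. Then
\[
\Bigl(1-\frac{\chi(2)^2}4\Bigr)\frac{L(1,f,\Ad\otimes\chi)}{\pi\Omega_\Q}
\]
is integral.
\end{thm}

\begin{proof}
We follow \cite{Shi75,Stu}. Put $M=4Nc^2$ and $\vartheta_\chi(z)=\sum_{n\in\Z}\chi(n)e^{2\pi in^2z}$. Let $j(\gamma,z)$ be the theta multiplier. Let $\mathcal E(z)$ be the value at $s=0$ of
\[
y^{s/2}\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(M)}\chi(d_\gamma)\,j(\gamma,z)^{-3}\,|j(\gamma,z)|^{-2s}.
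\]
Put $h=\pi^{-2}L^M(2,\chi^2)\,\vartheta_\chi\mathcal E$. Unfolding, with the series below understood by analytic continuation, gives
\begin{equation}\label{E:Sturm}
\pi^2(h,f)_M=\frac1{2\pi}\,L^M(2,\chi^2)\sum_{n\geq1}\chi(n)a_{n^2}n^{-2}=\frac{e_2}{2\pi}\,L(1,f,\Ad\otimes\chi).
\end{equation}
Here $e_2=1-\chi(2)^2/4$ if $N$ is odd, and $e_2=1$ otherwise. By Lemma \ref{L:projection} and (Q1), it suffices to show that the Fricke transform of $h$ at level $M$ is integral.

The transform of $\vartheta_\chi$ is a unit times $\vartheta_{\overline\chi}(Nz)$. The transform of $\mathcal E$ is computed in \cite[Proposition 1]{Shi75}. Since $\chi^2\neq1$, the terms of index $n\leq0$ vanish at $s=0$, so $\mathcal E$ is holomorphic. Up to a unit, the transform of $\pi^{-2}L^M(2,\chi^2)\mathcal E$ is $\sum_{n\geq1}b_ne^{2\pi inz}$, where for $n=tl^2$ with $t$ squarefree
\[
b_n=\frac{\sqrt t\,L^M(1,\omega_t)}\pi\sum_{ab\mid l,\ (ab,M)=1}\mu(a)\,\omega_t(a)\,\chi(b)^2\,\frac l{ab}.
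\]
Here $\omega_t$ is the odd primitive character attached to $\chi\cdot\bigl(\frac{-tM}\cdot\bigr)$.

The finite sum is integral, and so are the inverse Euler factors at the primes dividing $M$. The $p$-part of $\omega_t$ is the Legendre symbol if $p\mid t$, and is trivial otherwise. The formula for $L(1,\omega_t)$ in terms of a Gauss sum therefore gives $\sqrt t\,L(1,\omega_t)/\pi\sim B_{1,\overline\omega_t}$. Since $\omega_t^2=\chi^2\neq1$, the conductor of $\omega_t$ is not a power of $p$. Hence this Bernoulli number is integral.
\end{proof}

\section{Selmer groups in cyclic $p$-extensions}\label{S:Selmer}

In this section we prove Theorem \ref{T:Selmer}. Put $\Wb=\Ad^0\rb$, and let $S$ be the set of primes dividing $2ND_E$. We take $k$ large enough that the composition factors $\chi_1,\dots,\chi_d$ of $k[\Gal(E/\Q)]$ are one-dimensional. The letter $\chi$ denotes one of them. Each $\chi$ is even and unramified at $p$.

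\subsection{Local conditions}
Let $U$ be a finite $k[G_\Q]$-module on which $G_\Q$ acts through an abelian quotient unramified at $p$. For a finite set $\Sigma$ of primes not containing $p$, let
\[
H_\Sigma(U)\subset H^1(\Q,\Wb\otimes U)
\]
be the group of classes that are finite flat at $p$ and unramified outside $\Sigma\cup\{p\}$. Flatness can be tested on the inertia group $I_p$. It says that the restriction of the class lies in $L_p\otimes U$, for a fixed subspace $L_p$ of $H^1(I_p,\Wb)$.

We have $H^0(\Q,\Wb\otimes U)=0$. If $M$ is unramified outside $\Sigma$, each local condition for $U\otimes M$ is the vanishing of a map into the tensor product of a fixed vector space with $M$. It follows that
\begin{equation}\label{E:leftexact}
M\longmapsto H_\Sigma(U\otimes M)\quad\text{is left exact on such modules }M.
\end{equation}

Fix $m$. Call a prime $q\notin S$ \emph{good} if $q\equiv1\pmod{p^m}$, $q$ splits completely in $E$, and $\rb(\Frob_q)$ has eigenvalues $2$ and $1/2$. For a good prime $q$, fix a surjection $\widetilde\alpha_q:G_\Q\to\Z/p^m$ of conductor $q$, and let $\alpha_q$ be its reduction modulo $p$.

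The eigenvalues of $\Frob_q$ on $\Wb\otimes\chi$ are $4$, $1$ and $1/4$, and only the eigenvalue $1$ contributes to local cohomology. So we can identify
\[
H^i(\Q_q,\Wb\otimes\chi)=H^i(\Q_q,k).
\]
This space has dimension $1,2,1$ for $i=0,1,2$. The cup product on $H^1(\Q_q,k)$ is alternating and non-degenerate.

\subsection{Choice of auxiliary primes}
In this subsection we extend scalars to $\kb$.

\begin{lemma}\label{L:Chebotarev}
\noindent
\begin{itemize}
\item[(1)] There is a good prime $q_1$ modulo which no element of $S$ is a $p$-th power.
\item[(2)] Let $Q$ be a finite set of good primes containing $q_1$. Let $x\in H^1(\Q,\Wb\otimes\chi)$ and $y\in H^1(\Q,\Wb(1)\otimes\chi^{-1})$ be non-zero. Then there is a good prime $q'\notin Q$ with the following properties.
\begin{itemize}
\item[(i)] Every $q\in Q$ is a $p$-th power modulo $q'$.
\item[(ii)] $\alpha_{q_1}(\Frob_{q'})\neq0$, and $\alpha_q(\Frob_{q'})=0$ for the other $q\in Q$.
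\item[(iii)] The localizations of $x$ and $y$ at $q'$ are unramified and non-zero.
\end{itemize}
\end{itemize}
\end{lemma}

\begin{proof}
By (H) and Dickson's classification, the image of $\rb$ has a normal subgroup $\mathsf G$ conjugate to some $\SL_2(\F_{p^r})$, with abelian quotient of order prime to $p$. Put $E_*=E(\mu_{p^m})$. Let $L_1$ be generated over $E_*$ by the $p$-th roots of the elements of $S\cup Q$ and by the fields cut out by the $\alpha_q$, $q\in Q$. For (1) we take $Q$ empty.

The $p$-th roots are independent over $E_*$, because $E_*/\Q$ is abelian. The $\alpha_q$ are independent over $E_*$, because $E_*$ is unramified at $Q$. The two resulting extensions of $E_*$ are linearly disjoint, since $G_\Q$ acts on their Galois groups by the cyclotomic character and by the trivial character. Moreover, $L_1/E_*$ is a $p$-extension and $\mathsf G$ is perfect of index prime to $p$. So $L_1$ is linearly disjoint from $E_*(\rb)$ over $E_*$.

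Thus we can prescribe any element of $\Gal(L_1/E_*)$, together with the condition that $\rb$ take the value $\mathrm{diag}(2,1/2)$. Chebotarev's theorem gives (1). It also gives $\sigma\in G_{E_*}$ such that any prime with Frobenius $\sigma$ in $L=L_1(\rb)$ is good and satisfies (i) and (ii).

The last term of the derived series of $\Gal(L/\Q)$ is isomorphic to $\mathsf G$ through $\rb$. We have $H^0(\mathsf G,\Wb)=H^1(\mathsf G,\Wb)=0$, as $p\geq7$ \cite[Lemma 2.48]{DDT}. So $x$ and $y$ restrict to non-zero homomorphisms on $G_L$. By absolute irreducibility, their images span $\Wb\otimes\kb$.

Let $\mathrm{pr}$ be the projection onto the line $\Wb/(\sigma-1)\Wb$. For $g\in G_L$ we have $\mathrm{pr}\,x(g\sigma)=\mathrm{pr}\,x(g)+\mathrm{pr}\,x(\sigma)$. The set of $g$ for which this vanishes is empty or is a coset of a subgroup of index at least $p$. The same holds for $y$. Two such cosets do not cover $G_L$. Choose $g$ outside both, and choose $q'$ with Frobenius $g\sigma$ in a finite extension of $L$ that trivializes $x$ and $y$.
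\end{proof}

Let $Q$ be a finite set of good primes, and let $\alpha=\sum_{q\in Q}c_q\alpha_q$ with all $c_q\in\kb^\times$. For $q\in Q$, the restriction $\alpha|_q\in H^1(\Q_q,\kb)$ is ramified, hence non-zero. Let $H(\alpha,\chi)$ be the subspace of $H_Q(\chi)\otimes\kb$ on which the localization at each $q\in Q$ lies in the line $\kb\,\alpha|_q$.

\begin{lemma}\label{L:transverse}
There is a constant $s_0$, independent of $m$, with the following property. There are a set $Q\ni q_1$ of at most $s_0$ good primes and an element $\alpha$ as above such that $H(\alpha,\chi_i)=0$ for all $i$.
\end{lemma}

\begin{proof}
Start with $Q=\{q_1\}$ and $\alpha=\alpha_{q_1}$. Then $\dim H(\alpha,\chi)\leq\dim H_\emptyset(\chi)+1$, which is independent of $m$. It suffices to show that one new prime can be made to lower $\sum_i\dim H(\alpha,\chi_i)$ whenever this sum is positive.

Suppose that $0\neq x\in H(\alpha,\chi)$. By the Greenberg--Wiles formula \cite[\S\,2.3]{DDT}, $H(\alpha,\chi)$ has the same dimension as its dual Selmer group. Indeed, the global $H^0$ terms vanish, and at each prime other than $p$ the local condition has the dimension of the local $H^0$. The term $+1$ at $p$, given by Fontaine--Laffaille theory, cancels the term $-1$ at infinity. Choose $y\neq0$ in the dual Selmer group, and choose $q'$ by Lemma \ref{L:Chebotarev}(2).

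Put $\alpha'=\alpha+c\,\alpha_{q'}$ with $c\in\kb^\times$. By (i), $\alpha_{q'}$ is locally trivial at every $q\in Q$, so the conditions at $Q$ do not change. By (ii), $\alpha|_{q'}$ spans the unramified line. So the lines $\ell_c=\kb\,\alpha'|_{q'}$ are pairwise distinct and differ from the unramified line.

For each $i$, consider the classes that satisfy the old conditions away from $q'$, with no condition at $q'$. Let $Y_i\subset H^1(\Q_{q'},\kb)$ be the image of their localization at $q'$, and let $Z_i$ be its kernel. Then
\[
\dim H(\alpha',\chi_i)=\dim Z_i+\dim(Y_i\cap\ell_c).
\]
The same formula gives $\dim H(\alpha,\chi_i)$, with the unramified line in place of $\ell_c$. For all but at most one $c$, we have $\dim(Y_i\cap\ell_c)=\max(0,\dim Y_i-1)$. This is the least possible value for any line. So for all but finitely many $c$, none of the dimensions increases.

Finally let $\chi_i=\chi$. By global reciprocity, $Y_i$ is orthogonal to the localization of $y$. By (iii), $Y_i$ therefore lies in the unramified line, and it contains the non-zero localization of $x$. So $Y_i$ is the unramified line, and $\dim H(\alpha',\chi)=\dim H(\alpha,\chi)-1$.
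\end{proof}

\subsection{Proof of Theorem \ref{T:Selmer}}
Let $Q$ and $\alpha$ be as in Lemma \ref{L:transverse}. Put
\[
\Lambda=k[(\Z/p^m)^Q]=k[[T_q:q\in Q]]/(T_q^{p^m}),
\]
where $1+T_q$ is the generator of the factor indexed by $q$. The group $G_\Q$ acts on every $\Lambda$-module through $(\widetilde\alpha_q)_{q\in Q}$. The ring $\Lambda$ is self-injective, so every finite $\Lambda$-module is the kernel of a map of finite free modules. Put $X_\chi=\Hom_\Lambda(H_Q(\chi\otimes\Lambda),\Lambda)$. By \eqref{E:leftexact},
\begin{equation}\label{E:represent}
H_Q(\chi\otimes M)=\Hom_\Lambda(X_\chi,M)
\end{equation}
functorially in the finite $\Lambda$-module $M$. The minimal number of generators of $X_\chi$ is $r_\chi=\dim H_Q(\chi)$. It is at most $\dim H_\emptyset(\chi)+s_0$. From now on $m$ is large compared with these bounds.

\emph{Step 1: the Fitting ideal of $X_\chi$ contains an element $P_\chi\notin(T_q)_{q\in Q}^{\,r_\chi+1}$.}
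Let $k'/k$ be a finite extension containing the $c_q$. Make $k'[t]/(t^j)$ a $\Lambda$-algebra by $T_q\mapsto c_qt$, for $j\leq p^m$. Then $g\in G_\Q$ acts on $k'[t]/(t^2)$ by $1+\alpha(g)t$.

Suppose that $x\in H_Q(\chi\otimes k')$ lifts to $H_Q(\chi\otimes k'[t]/(t^2))$. Then $\alpha\cup x=0$. So the localization of $x$ at each $q\in Q$ is a multiple of $\alpha|_q$, and $x=0$ by Lemma \ref{L:transverse}.

By \eqref{E:represent}, $X_\chi\otimes_\Lambda k'[t]/(t^2)$ therefore has no free summand, and so is killed by $t$. By Nakayama's lemma, $X_\chi\otimes_\Lambda k'[t]/(t^{r_\chi+1})$ is killed by $t$ as well. Its Fitting ideal is thus $(t^{r_\chi})\neq0$. Fitting ideals commute with base change, so Step 1 follows.

Lift the $P_{\chi_i}$ to $k[[T_q:q\in Q]]$, and let $P$ be the product of the lifts. The order of $P$ at the origin is at most a constant $R$ independent of $m$.

\emph{Step 2: there are integers $n_q\geq1$, for $q\neq q_1$, such that the substitution}
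\begin{equation}\label{E:subst}
T_{q_1}\longmapsto T,\qquad T_q\longmapsto T^{p^{n_q}}\quad(q\neq q_1)
\end{equation}
\emph{sends $P$ to a series of order at most $C_1$, where $C_1$ is independent of $m$.}
For any non-zero power series, some such substitution has non-zero image. This follows by induction on the number of variables: remove the largest power of the last variable, set that variable equal to $0$, and then take the last exponent large. The order of the image depends on only finitely many coefficients. As $k$ is finite, the set of series of order at most $R$ in at most $s_0$ variables is compact. This gives a uniform bound $C_1$.

\emph{Step 3: the field $F$.}
Let $F$ be cut out by $\widetilde\alpha_{q_1}+\sum_{q\neq q_1}p^{n_q}\widetilde\alpha_q$. This character is congruent to $\alpha_{q_1}$ modulo $p$. So $F$ is cyclic of degree $p^m$, the prime $q_1$ is totally ramified, and every prime of $S$ is inert. Properties (1) and (2) follow.

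The map $\Lambda\to\Lambda_F=k[\Gal(F/\Q)]=k[T]/(T^{p^m})$ is the substitution \eqref{E:subst}. Write $X_\chi\otimes_\Lambda\Lambda_F=\bigoplus_jk[T]/(T^{e_j})$. Its Fitting ideal $(T^{\sum e_j})$ contains the image of $P_\chi$, which has order at most $C_1<p^m$. So $\sum e_j\leq C_1$, and \eqref{E:represent} gives
\[
\dim H_Q(\chi\otimes\Lambda_F)\leq C_1 .
\]
For $\ell\in S$ there is one place of $F$ above $\ell$. By Shapiro's lemma and the local Euler characteristic formula, $H^1(\Q_\ell,\Wb\otimes\chi\otimes\Lambda_F)$ has dimension at most $6$. Hence $\dim H_{S\cup Q}(\chi\otimes\Lambda_F)\leq C_1+6\,\#S$.

Finally, Shapiro's lemma embeds $\Sel(EF)[\varpi]$ in $H_{S\cup Q}(k[\Gal(E/\Q)]\otimes\Lambda_F)$. Filter $k[\Gal(E/\Q)]$ by the $\chi_i$ and use \eqref{E:leftexact}. This gives (3), with $C=d\,(C_1+6\,\#S)$.\qed

\section{Non-vanishing modulo $p$ of twisted $L$-values}\label{S:nonvanishing}

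\begin{thm}\label{T:nonvanishing}
Let $\chi$ be a primitive Dirichlet character of conductor $M$ prime to $3p$. For all $n$ outside a set of density zero, every primitive character $\varepsilon$ modulo $3^n$ satisfies
\[
L(1,f\otimes\chi\varepsilon)\sim\Omega^\pm,\qquad\pm=\chi\varepsilon(-1).
\]
\end{thm}

The existence of some twist with unit value goes back to Ash and Stevens \cite{AS}, and twists of prime power conductor were studied by Kim and Sun \cite{KS}. We need the density statement so that one $\varepsilon$ serves for several $\chi$. The trace argument in \S\,\ref{SS:trace} is that of Washington \cite{Was}.

\subsection{Vanishing criteria for modular symbols}
Let $\cV$ be the $\kb$-span of the functions
\[
x\longmapsto\overline\varphi^\pm(3^ix+t)\qquad(i\geq0,\ t\in\Q)
\]
on $\mathbb P^1(\Q)$. Every $\theta\in\cV$ is $\Z$-periodic and vanishes at $\infty$. It also has a \emph{level}, by which we mean an integer $L$ with these two properties:
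\begin{itemize}
\item for $\gamma\in\Gamma(L)$, the difference $\theta(\gamma x)-\theta(x)$ is independent of $x$;
\item for every prime $r\equiv1\pmod L$, we have $\theta(rx)+\sum_{j\bmod r}\theta((x+j)/r)=a_r\theta(x)$.
\end{itemize}
Both follow from the corresponding properties of $\varphi^\pm$. Every multiple of a level is a level.

The second part of the next lemma is a form of Ihara's lemma.

\begin{lemma}\label{L:Ihara}
An element $\theta\in\cV$ is zero in each of the following cases.
\begin{itemize}
\item[(1)] $\theta$ is invariant under a congruence subgroup of $\SL_2(\Z)$.
\item[(2)] $\theta$ is $\Z[1/r]$-periodic for some prime $r$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) We may assume that $\theta$ is invariant under $\Gamma(L)$, with $L$ a level. By (H) there is a prime $r\equiv1\pmod{pL}$ with $a_r\not\equiv2$. The points $rx$ and $(x+jL)/r$ are $\Gamma(L)$-equivalent to $x$. So $a_r\theta=(r+1)\theta=2\theta$, and $\theta=0$.

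(2) The function $\theta$ is invariant under the upper unipotent subgroup of $\SL_2(\Z[1/r])$. It is therefore also invariant under the conjugate of that subgroup by $\left(\begin{smallmatrix}1&0\\L&1\end{smallmatrix}\right)$. After conjugation in $\GL_2(\Q)$, these two groups contain the upper and the lower unipotent matrices with entries in a non-zero ideal of $\Z[1/r]$. By Vaserstein's theorem \cite{Vas}, they generate a subgroup of finite index in $\SL_2(\Z[1/r])$. This is a congruence subgroup by \cite{Ser}, so (1) applies.
\end{proof}

\begin{prop}\label{P:density}
Let $\theta\in\cV$, let $\mu\geq1$, and let $a_0$ be an integer prime to $3$. Let $\mathcal B$ be a set of positive integers of positive upper density. Suppose that $\theta(a/3^n)=0$ for all $n\in\mathcal B$ and all $a\equiv a_0\pmod{3^\mu}$. Then $\theta=0$.
\end{prop}

\begin{proof}
Let $L$ be a level divisible by $2\cdot3^\mu$. Fix $b_0$ prime to $L$ with $b_0\equiv-a_0\pmod{3^\mu}$. For coprime integers $b\equiv b_0$ and $c\equiv1\pmod L$, put
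\[
F_n(b,c)=\theta(a/c),\qquad\text{where }3^na\equiv b\pmod c .
\]
As a function of $n$, this is periodic modulo the order of $3$ in $(\Z/c)^\times$.

\emph{Step 1: for $n\in\mathcal B$, the value $F_n(b,c)$ depends only on $n$, $b$ and the class of $c$ modulo $bL$.}
Choose $a\equiv0\pmod L$ in the definition, and put $a'=(3^na-b)/c$. Then $a'\equiv a_0\pmod{3^\mu}$, so $\theta(a'/3^n)=0$. Choose
\[
\gamma=\begin{pmatrix}a&\beta\\c&d'\end{pmatrix}\in\SL_2(\Z),\qquad\gamma\equiv w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\pmod L .
\]
Then $\gamma^{-1}(a'/3^n)=e/b$, where $e=d'a'-3^n\beta$. We have $e\equiv3^n\pmod L$ and $ce+d'b=3^n$. Hence $ce\equiv3^n\pmod{bL}$.

Put $\theta'(z)=\theta(wz)-\theta(0)$. This function is $L\Z$-periodic, because $w\left(\begin{smallmatrix}1&L\\0&1\end{smallmatrix}\right)w^{-1}$ lies in $\Gamma(L)$ and fixes $0$. Since $\gamma\in\Gamma(L)w$,
\[
-F_n(b,c)=\theta(\gamma(e/b))-\theta(\gamma\infty)=\theta'(e/b).
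\]
The right side depends only on $b$ and on $e$ modulo $bL$, which proves Step 1.

By the pigeonhole principle, there is a positive multiple $s$ of $L$ such that $\mathcal B'=\mathcal B\cap(\mathcal B-s)$ has positive upper density.

\emph{Step 2: $\theta(3^sx)=\theta(x)$ for every $x=a/c$ in lowest terms with $c\equiv1\pmod L$.}
We may assume $c\neq1$. Let $o$ be a common multiple of $L$ and of the order of $3$ modulo $c$. For some $\nu$, the set $\mathcal B''=\mathcal B'\cap(\nu+o\Z)$ has positive upper density. Choose a prime $b\nmid c-1$ with $b\equiv b_0\pmod L$ and $b\equiv3^{\nu+s}a\pmod c$. For $n\in\mathcal B''$ we then have
\[
F_n(b,c)=\theta(3^sx),\qquad F_{n+s}(b,c)=\theta(x).
\]
By Dirichlet's theorem, choose successively primes $c_i=1+Lt_i$ satisfying three congruences:
\[
c_i\equiv1+L\pmod{L^2},\qquad c_i\equiv c\pmod b,\qquad c_i\equiv-1\pmod\ell\ \text{ for each prime }\ell\mid t_1\cdots t_{i-1}.
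\]
The moduli are coprime, since each $t_j$ is prime to $bL$. The $t_i$ are odd and pairwise coprime. Let
\[
Y_i=\{n\equiv\nu\ (\mathrm{mod}\ L)\ :\ F_n(b,c_i)=\theta(3^sx),\ F_{n+s}(b,c_i)=\theta(x)\}.
\]
This set is periodic modulo $Lt_i$, and it contains $\mathcal B''$ by Step 1.

Suppose that $\theta(3^sx)\neq\theta(x)$. Then $Y_i$ and $Y_i+s$ are disjoint. So $Y_i$ occupies at most half of the classes modulo $Lt_i$ that lie in $\nu+L\Z$. By the Chinese remainder theorem, $Y_1\cap\dots\cap Y_j$ has density at most $2^{-j}$, for every $j$. This contradicts the positive upper density of $\mathcal B''$, and Step 2 is proved.

The function $D(x)=\theta(3^sx)-\theta(x)$ belongs to $\cV$. By Step 2 it vanishes on the orbit $\Gamma(L)\cdot0$. Let $L'$ be a level of $D$ divisible by $L$. For $\gamma\in\Gamma(L')$ we get $D(\gamma x)-D(x)=D(\gamma0)-D(0)=0$. So $D=0$ by Lemma \ref{L:Ihara}(1). Then $\theta$ is $\Z[1/3]$-periodic, and $\theta=0$ by Lemma \ref{L:Ihara}(2).
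\end{proof}

For a prime $r\neq p$, define an operator $\Delta_r$ on $\cV$ by
\[
\Delta_r\theta(x)=\theta(x)-\frac1r\sum_{t\bmod r}\theta\Bigl(x+\frac tr\Bigr).
\]

\begin{lemma}\label{L:depletion}
For distinct primes $r_1,\dots,r_j\neq p$, we have $\Delta_{r_1}\cdots\Delta_{r_j}\overline\varphi^\pm\neq0$.
\end{lemma}

\begin{proof}
We use induction on $j$. Let $\theta=\Delta_{r_2}\cdots\Delta_{r_j}\overline\varphi^\pm\neq0$, and let $r=r_1$. The Hecke operator at $r$ commutes with the other $\Delta_{r_i}$. So
\[
\sum_{t\bmod r}\theta\Bigl(\frac{x+t}r\Bigr)+\kappa\,\theta(rx)=a_r\theta(x),
\]
where $\kappa=0$ if $r\mid N$ and $\kappa=1$ otherwise. If $\Delta_r\theta=0$, then $\theta$ has period $1/r$, and the relation becomes $r\,\theta(x/r)=a_r\theta(x)-\kappa\,\theta(rx)$. This shows that if $\theta$ has period $r^{-i}$, then it has period $r^{-i-1}$. Lemma \ref{L:Ihara}(2) now gives $\theta=0$, a contradiction.
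\end{proof}

\subsection{Proof of Theorem \ref{T:nonvanishing}}\label{SS:trace}
We prove the statement with $\chi$ and $\varepsilon$ replaced by their inverses. Enlarge $k$ so that it contains $\mu_3$ and the reductions of the values of $\chi$. Let $3^\mu$ be the exact power of $3$ dividing $\#k-1$, and let $\zeta\in k$ be a primitive $3^\mu$-th root of unity. Fix the sign $\pm=\chi\varepsilon(-1)$, and put
\[
\theta_\chi(x)=\sum_{b\bmod M}\chi(b)\,\overline\varphi^\pm\Bigl(x+\frac bM\Bigr),\qquad\theta_j(x)=\sum_{t\bmod3^\mu}\zeta^{jt}\,\theta_\chi\Bigl(x+\frac t{3^\mu}\Bigr).
\]
These functions belong to $\cV$, and $\theta_\chi(-x)=\varepsilon(-1)\theta_\chi(x)$.

Gauss sums of conductor prime to $p$ are units. So by Birch's formula, the integral number $L(1,f\otimes\overline{\chi\varepsilon})/\Omega^\pm$ fails to be a unit exactly when
\begin{equation}\label{E:vanish}
\sum_{a\bmod3^n}\varepsilon(a)\,\theta_\chi(a/3^n)=0\quad\text{in }\kb .
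\end{equation}
Suppose that \eqref{E:vanish} holds with $n>2\mu$. There is an integer $u$ prime to $3$ such that $\varepsilon(1+3^{n-\mu}t)=\zeta^{ut}$ for all $t$.

Let $a_0$ be prime to $3$. Multiply \eqref{E:vanish} by $\varepsilon(a_0)^{-1}$ and take the trace from $k(\mu_{3^{n-1}})$ to $k$. This extension has $3$-power degree, and a root of unity of $3$-power order that is not in $k$ has trace zero. So only the terms with $a\in\pm a_0(1+3^{n-\mu}\Z)$ survive, and the two signs contribute equally. We obtain
\[
\theta_j(a_0/3^n)=0\qquad\text{whenever }ja_0\equiv u\pmod{3^\mu}.
\]

If the theorem is false, this holds for one sign and one class $u$ modulo $3^\mu$, for all $n$ in a set of positive upper density. Proposition \ref{P:density} then gives $\theta_j=0$ for every $j$ prime to $3$. The sum of these $\theta_j$, with $j$ taken modulo $3^\mu$, is $3^\mu\Delta_3\theta_\chi$. Hence $\Delta_3\theta_\chi=0$. The usual identities for Gauss sums give
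\[
\sum_{b\bmod M}\chi(b)^{-1}\,\theta_\chi\Bigl(x+\frac bM\Bigr)=\chi(-1)\,M\,\Bigl(\prod_{r\mid M}\Delta_r\Bigr)\overline\varphi^\pm(x).
\]
Therefore $\bigl(\prod_{r\mid3M}\Delta_r\bigr)\overline\varphi^\pm=0$, which contradicts Lemma \ref{L:depletion}.\qed

\end{document}
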